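# Symplectic Khovanov homology is Khovanov homology over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symplectic arc algebra is formal over $\mathbb Z$. We deduce the Seidel–Smith conjecture with integer coefficients, previously known only in characteristic zero. The isomorphism identifies Waldron's elementary saddle maps with Khovanov's. As a consequence, symplectic Khovanov homology underlies a bigraded functor on link cobordisms with no sign ambiguity.

## 1. Results

Seidel and Smith [SS] attach to a crossingless matching $X$ of $2n$ points in the plane a Lagrangian $L_X\cong(S^2)^n$ in an affine variety $\mathcal Y_n$. If $(X,X')$ is a bridge diagram of an oriented link $\mathfrak L$, then $Kh_{\rm symp}(\mathfrak L)$ is $HF^*(L_X,L_{X'})$, shifted in degree. They conjectured that this is Khovanov homology with its bigrading collapsed. The *symplectic arc algebra* $\mathcal A_n$ is the Floer $A_\infty$-algebra of the matchings of $\{1,\dots,2n\}$ in the upper half-plane.

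**Previous results.**

- Waldron [W] proved that $Kh_{\rm symp}$ is functorial up to sign for cobordisms in $\mathbb R^3\times[0,1]$, as a first step towards the conjecture.
- Abouzaid and Smith [AS1, AS2] proved that $H^*(\mathcal A_n;\mathbb Z)$ is Khovanov's arc algebra $H_n$. Over fields of characteristic zero, they proved that $\mathcal A_n$ is formal and that the conjecture holds.
- Also in characteristic zero, Cheng [C] recovered the second grading, and Mak and Smith [MS] extended formality to Fukaya–Seidel categories.
- LePage and Shende [LS] identified a different symplectic invariant, due to Aganagic, with integral Khovanov homology. For the Seidel–Smith invariant the comparison has remained limited to characteristic zero; see [LS, AHM].

**Theorem A.** For every $n$, the algebra $\mathcal A_n$ is formal over $\mathbb Z$.

**Theorem B.** For every bridge diagram $(X,X')$ of an oriented link $\mathfrak L$ there are isomorphisms
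$$Kh^d_{\rm symp}(\mathfrak L;\mathbb Z)\cong\bigoplus_{i-j=d}Kh^{i,j}(\mathfrak L;\mathbb Z).$$
After one choice for each $n$, they are determined up to an overall sign. Suppose an oriented saddle is specified by an arc $\delta$ that joins endpoints of two different arcs of $X$ and is otherwise disjoint from $X$. Then these isomorphisms carry Waldron's map $f_\delta$ to Khovanov's saddle map, up to sign.

By universal coefficients, the groups also agree over every coefficient ring, including $\mathbb F_2$.

**Corollary C.** $Kh_{\rm symp}(-;\mathbb Z)$ is the collapse of a functor from oriented links and cobordisms in $S^3\times[0,1]$ to bigraded abelian groups, with no sign ambiguity.

This functor is obtained by transport along Theorem B. I do not prove that it agrees with Waldron's maps for births, deaths, or isotopies that move the bridge points.

**Method.** We embed the Lagrangians in a highest weight category and deform it by twisted coefficients $q_1,\dots,q_{2n}$. The deformation is determined by its behaviour along the walls $q_i=q_j$. These walls are homogeneous in $t_i=q_i-1$, which produces an integral second grading and forces formality.

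Reconstruction from codimension one is an idea of Andersen–Jantzen–Soergel [AJS] and Fiebig [F], and §5 is modelled on the algorithm of Braden–MacPherson [BM]. The quotient in §3 adapts the Abouzaid–Seidel localisation construction of Fukaya–Seidel categories. Obtaining a highest weight category from dual exceptional collections goes back to Beilinson–Ginzburg–Soergel and Bezrukavnikov. The objects in §4 are versions of those in [MS].

We use Floer theory only for closed exact Lagrangians in Stein manifolds, as in [S], where the signed counts are integers. We pass freely to dg models and twisted complexes. We write $\hom$ for morphism complexes and $\mathrm{Hom}^*$ for their cohomology.

## 2. Lagrangians of arcs

### 2.1 The categories

Let $C\subset\mathbb C$ be closed and discrete. Let $p$ be entire with simple zeros exactly at $C$, and a polynomial if $C$ is finite. Put $A=\{uv=p(z)\}\subset\mathbb C^3$, and let
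$$Y=Y_n(C)=\{(Q,U,V): Q\text{ monic of degree }n,\ \deg U,\deg V<n,\ UV\equiv p \bmod Q\}\subset\mathbb C^{3n}.$$
For finite $C$ this is an open subset of $\mathrm{Hilb}^n(A)$. The part of $Y$ where the roots of $Q$ lie in a disc $D$ depends only on $C\cap D$: multiply $u$ and $v$ by a square root of the ratio of the two functions $p$. Thus $Y$ is always a Stein manifold.

On the set $Y^\circ$ where $Q$ has simple roots, a point is an unordered $n$-tuple of points of $A$. The product of the forms $dz\wedge du/u$ extends to a holomorphic volume form on $Y$, which defines gradings.

An *arc system* $X$ consists of $n$ disjoint embedded arcs, each meeting $C$ exactly in its endpoints. An arc $\gamma$ gives the sphere $\{z\in\gamma,\ |u|=|v|\}$ in $A$. The product $L_X\subset Y^\circ$ of these spheres is Lagrangian for the Kähler potential $\phi=\sum(|z_j|^2+|u_j|^2+|v_j|^2)$. We often write $X$ for $L_X$.

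For every compact $K\subset Y^\circ$ there is an exhausting Kähler potential on $Y$ equal to $\phi$ near $K$. Indeed, take a cutoff $\chi$ that is $0$ near $K$ and $1$ outside a compact subset of $Y^\circ$. For small $\varepsilon>0$, the function $\phi+\varepsilon\chi\|\cdot\|^2$ is continuous and strictly plurisubharmonic. Apply Richberg smoothing away from $K$.

Enumerate the countably many arc systems that we use. Choose the perturbation data for the first $m$ of them to be supported in a compact set $K_m\subset Y^\circ$. This suffices for transversality, since all boundaries of curves lie in $Y^\circ$. We obtain an $A_\infty$-category $\mathcal F_n(C)$ over $\mathbb Z$. By the maximum principle, each finite set of objects spans a full subcategory of the Fukaya category of a Stein domain.

For $|C|=2n$ we have $Y=\mathcal Y_n$, and the $L_X$ are the Seidel–Smith Lagrangians, up to deformation of the Kähler form and Lagrangian isotopy [M, Theorems 1.1 and 1.2; AS1, §5].

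### 2.2 Twisted coefficients

Put $N=2n$ and
$$S=\mathbb Z[t_1,\dots,t_N],\qquad R=\mathbb Z[[t_1,\dots,t_N]],\qquad q_j=1+t_j .$$
The ring $R$ is regular and flat over $S$, and its finitely generated projective modules are free. Its maximal ideals are $(\ell,t_1,\dots,t_N)$ for primes $\ell$. We regard $\mathbb Z$ and every prime field $k$ as $R$-algebras by setting $t_j=0$.

Suppose the points of $C$ are coloured by $1,\dots,N$. Let $F_j$ be the sum of the divisors $\{Q(c)=U(c)=0\}$ over the points $c$ of colour $j$. The sphere of an arc meets the lines $\{z=c,\ u=0\}$ at its two endpoints once each. The signs are opposite, because the sum of all these lines is the divisor of $u$.

Call $X$ *coloured* if each arc has endpoints of equal colour. Then each $\mathcal O(F_j)$ is trivial on $L_X$, uniquely up to homotopy. Extend the trivialisations over Floer chords. Weight each curve by $\prod q_j^{c_j}$, where the $c_j$ are its relative Chern numbers. This gives an $R$-linear category of coloured systems, whose reduction at $t=0$ is a full subcategory of $\mathcal F_n(C)$.

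**Lemma 1.** Consider a pretriangulated dg category over $\Lambda=\mathbb Z$ or $R$, with perfect morphism complexes.

(a) Suppose that over every $\mathbb F_\ell$ we have $X\cong X'$, and that there $\mathrm{End}^*(X)$ is even and one-dimensional in degree $0$. Then $X\cong X'$.

(b) If $X$ is generated by a given exceptional collection over every $\mathbb F_\ell$, then it is so generated over $\Lambda$.

*Proof.* An object that vanishes over every $\mathbb F_\ell$ is zero, by Nakayama's lemma for its endomorphism complex. In (a), parity shows that $\mathrm{Hom}^*(X,X')$ is free and commutes with reduction. Apply the first sentence to the cone of a generator of $\mathrm{Hom}^0$. In (b), apply it to the component of $X$ orthogonal to the collection. ∎

### 2.3 Degrees

Grade an arc by a continuous real lift $\theta$ of $\frac1\pi\arg\dot\gamma$ modulo $1$. Its sphere then has phase $\theta+\frac12$.

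If the arcs of $X$ and $X'$ are in general position, then $L_X\cap L_{X'}$ is clean. A component is given by a bijection between the arcs, together with an intersection point for each pair. After a small perturbation, generators are tuples and degrees add. The index formula gives the following contributions to morphisms from $\gamma$ to $\gamma'$ (compare [KS]).

- A common endpoint gives one generator, of degree $\theta'-\theta+\vartheta/\pi$. Here $\vartheta\in(0,2\pi)$ is the anticlockwise angle from $\gamma'$ to $\gamma$.
- An interior crossing gives a circle, and hence generators of degrees $\lceil\theta'-\theta\rceil$ and $\lceil\theta'-\theta\rceil+1$.

Call a system *graphical* if its arcs are graphs over intervals of the real axis, graded by $|\theta|<\frac12$. Between graphical systems **all generators have degree at least $0$**. A common left endpoint has degree $0$ if $\gamma$ is above $\gamma'$, and degree $2$ otherwise. A left endpoint of one arc that is a right endpoint of the other has degree $1$.

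### 2.4 Local moves

**Lemma 2.** Let $D$ be an open topological disc, and let $Z$ be a system of $n-m$ arcs disjoint from $\overline D$. On any finite set of $m$-arc systems in $D$, the assignment $X\mapsto X\cup Z$ extends to an $A_\infty$-functor from their subcategory of $\mathcal F_m(C\cap D)$ to $\mathcal F_n(C)$. Moreover,
$$HF^*(X\cup Z,X'\cup Z)=HF^*(X,X')\otimes H^*(L_Z),$$
and the functor is $f\mapsto f\otimes1$ on cohomology.

*Proof.* Let $D'$ be a union of thin discs around the arcs of $Z$. The locus $\Omega\subset Y$ with $m$ roots in $D$ and $n-m$ roots in $D'$ is a product $\Omega_D\times\Omega_{D'}$ of Stein manifolds. Choose perturbations supported in $\Omega$.

For every polynomial $g$, the function $\max_{Q(z)=0}|g(z)|$ is plurisubharmonic. Since $D\cup D'$ is Runge, the maximum principle confines all curves to a compact subset of $\Omega$. Likewise, the subcategory of $\mathcal F_m(C\cap D)$ is computed in $\Omega_D$.

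Two Kähler potentials that make the given submanifolds Lagrangian give equivalent categories. To see this, make them equal and exhausting outside a large compact set and apply Moser's argument. We may therefore use a product potential on $\Omega$. Now apply the Künneth theorem [GPS, Theorem 1.5]. For Liouville manifolds it gives a fully faithful bilinear $A_\infty$-functor over $\mathbb Z$, which sends a pair of closed exact Lagrangians to their product. ∎

Until the end of §3, isomorphisms and triangles are understood up to shifts.

**Lemma 3.** The following hold over $\mathbb Z$, and over $R$ for coloured systems.

(a) Isotopies, and slides of one arc across another, give isomorphic objects.

(b) Let $\gamma_0,\gamma_1,\gamma_2$ be the sides of an embedded triangle with no point of $C$ inside, and let $Z$ be disjoint from the triangle. Then the objects $\gamma_i\cup Z$ form an exact triangle. At each vertex the map goes from $\gamma$ to $\gamma'$, where the interior angle runs anticlockwise from $\gamma'$ to $\gamma$.

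*Proof.* (a) Isotopies of arcs give Hamiltonian isotopies. A slide takes place in a disc with four marked points, and in $\mathcal Y_2$ it gives a Hamiltonian isotopy [SS; W, §4.2]. Apply Lemmas 2 and 1(a).

(b) For one arc and three marked points, over any field, this is the exact triangle of a Dehn twist [S, Lemma 16.13 and Corollary 17.17]. The degrees of its maps must sum to $1$. By §2.3 they sum to $1$ in the stated cyclic direction and to $5$ in the other. Lemma 2 adds $Z$.

The Floer group between two of the objects is a shift of $H^*(L_Z)$ over every field. It is therefore free over $\mathbb Z$ or $R$. Apply Lemma 1(a) to the cone of its lowest generator. ∎

## 3. A category of rays

Take $C$ to consist of the *main points* $1,\dots,N$ and the *auxiliary points* $w_h=N+2+\sqrt{-1}\,h$, for $h\in\mathbb Z$. Give $j$ the colour $j$, and give $w_h$ the colour $h$ modulo $N$. Let $W=\{\mathrm{Re}\,z>N+1\}$.

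For $\Lambda=R,\mathbb Z,k$, let $\mathcal Q_\Lambda$ be the dg quotient of our category by the subcategory $\mathcal N$ generated by systems having an arc in $W$.

A *ray* is an arc from a main point to an auxiliary point, called its *end*, whose part in $\overline W$ is a graph over $[N+1,N+2]$. A system is *tame* if each of its arcs is a ray or is disjoint from $\overline W$.

**Lemma 4.** Moving the ends of a tame system, while preserving their order, does not change its isomorphism class in $\mathcal Q_\Lambda$. If $X$ and $X'$ are tame and all ends of $X$ are above all ends of $X'$, then
$$\hom_{\mathcal Q_\Lambda}(X,X')\simeq CF^*(X,X';\Lambda).$$

*Proof.* Suppose a ray ends at $w_h$, and no ray ends at $w_{h+1},\dots,w_{h'}$. Over $R$, take $h'\equiv h$ modulo $N$. Let $\eta$ join $w_h$ to $w_{h'}$ just to the left of the auxiliary line. Lemma 3(b) gives a map from the system with this end raised to $w_{h'}$ to the original system. Its cone contains $\eta$, so it lies in $\mathcal N$. Any two choices of ends have a common raising, which proves the first claim.

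Iterating gives $X\leftarrow X_1\leftarrow X_2\leftarrow\cdots$, with all ends tending to $+\infty$. Given an arc in $W$, we can isotope $X_m$ off it for large $m$, by letting the rays climb near $\partial W$. Thus $\varinjlim HF^*(X_m,-)$ vanishes on $\mathcal N$, and so it computes morphisms from $X$ in the quotient. Under the height hypothesis, the arcs $\eta$ miss $X'$, so the direct system is constant. ∎

In particular, morphism complexes between tame systems are perfect and commute with change of coefficients. Those between graphical tame systems are represented by finite free complexes in degrees at least $0$. By Lemma 2, the Seidel–Smith Lagrangians embed fully faithfully in $\mathcal Q_{\mathbb Z}$.

Write $\tau_\delta$ for the clockwise half twist along an arc $\delta$.

**Lemma 5.** Let $X$ be tame. Suppose two of its rays, an arc $\delta$ joining their main points, and a segment of the auxiliary line bound a rectangle containing no other arcs or main points. Then $\tau_\delta^{\pm1}X\cong X$ in $\mathcal Q_{\mathbb Z}$.

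*Proof.* Arrange that the two ends are $w_h$ and $w_{h+1}$, with $w_{h-1}$ and $w_{h+2}$ unused. After the twist, one ray is a diagonal of the rectangle, and the other passes around the main endpoint of that diagonal.

Slide the second ray across the diagonal. It now passes around the auxiliary endpoint of the diagonal and reaches its own end from the right. By Lemma 3(b), with third side in $W$, we may cut it short at $w_{h-1}$ or $w_{h+2}$. The result is $X$ with its ends moved. ∎

A *basis* $b$ consists of $N$ disjoint rays, one from each main point, up to isotopy and moving the ends. Its rays are ordered by the heights of their ends. Any two bases are related by *Hurwitz moves*, which are the half twists of Lemma 5 applied to adjacent rays. Such a move exchanges the order of the two rays.

For an $n$-subset $\lambda\subset\{1,\dots,N\}$, let $\Delta^b_\lambda$ consist of the rays starting in $\lambda$. By choosing ends of the right colours, we regard it as an object of $\mathcal Q_R$.

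A raised copy of a ray meets that ray only at its main point. It crosses each higher ray once and misses the lower rays. Hence each $\Delta^b_\lambda$ is exceptional, and
$$\mathrm{Hom}^*(\Delta^b_\lambda,\Delta^b_\mu)=0\ \text{ unless some bijection }\lambda\to\mu\text{ moves every ray weakly upward.}\tag{1}$$

**Lemma 6.** Let $b'$ be obtained from $b$ by a Hurwitz move at the rays from $i$ and $j$, where the ray from $i$ is the lower one in $b$. The following hold in $\mathcal Q_R$.

(a) If $\lambda$ contains both or neither of $i,j$, then $\Delta^{b'}_\lambda\cong\Delta^b_\lambda$.

(b) If $\lambda=\kappa\cup\{i\}$ and $\mu=\kappa\cup\{j\}$, then the pairs $\Delta^b_\lambda,\Delta^b_\mu$ and $\Delta^{b'}_\lambda,\Delta^{b'}_\mu$ generate the same subcategory. One of the two objects is unchanged by the move.

(c) For these $\lambda,\mu$ we have $\hom(\Delta^b_\lambda,\Delta^b_\mu)\simeq[\,R\xrightarrow{t_i-t_j}R\,]$.

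*Proof.* Part (a) follows from Lemmas 5 and 1(a).

For (b), the diagonal in Lemma 5 is one of the old rays with its end moved, so the corresponding object is unchanged. Let $E$ consist of $\delta$ and the rays from $\kappa$. Over $\mathbb Z$, Lemma 3(b) shows that each pair generates the same subcategory as $E$ and the unchanged object. Apply Lemma 1(b).

For (c), there is exactly one bijection in (1), so the Lagrangians meet cleanly in one circle. For a suitable small perturbation, the Floer strips correspond to the two gradient lines of a height function on that circle [P]. Together they form an annulus. Capping it inside the two Lagrangians gives a sphere over a path from $i$ to $j$. By §2.2 the two weights have ratio $(q_i/q_j)^{\pm1}$. The differential is therefore $q_i\pm q_j$, up to a unit.

Suppose the sign is $+$. Then the two objects are mutually orthogonal over $\mathbb Q$, so $E$ is the direct sum of shifts of them. But $E$ meets its raised copy cleanly in $S^2$, so $\mathrm{End}^*(E)=H^*(S^2)$ and $E$ is indecomposable. Thus the differential is $q_i-q_j=t_i-t_j$. ∎

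Consequently all bases generate the same thick subcategory $\mathcal D_\Lambda\subset\mathcal Q_\Lambda$. It contains every system of $n$ rays, since such a system extends to a basis.

**Lemma 7.** Let $\mathfrak p\subset R$ be a prime containing at most one of the $t_i-t_j$ with $i<j$. For $\mu\ne\nu$, the complex $\hom(\Delta^b_\mu,\Delta^b_\nu)_{\mathfrak p}$ is acyclic unless $\mu\triangle\nu=\{i,j\}$ with $t_i-t_j\in\mathfrak p$. In that case it is acyclic or a shift of $R_{\mathfrak p}/(t_i-t_j)$.

*Proof.* Consider a Hurwitz move at two points whose difference of parameters is not in $\mathfrak p$. After localising, both pairs in Lemma 6(b) are orthogonal pairs of exceptional objects. They generate the same category and share one member, so their other members agree up to shift. Thus the move preserves every $\Delta^b_\lambda$ up to shift.

We may therefore reorder the rays freely, except that we must preserve the relative order of the special pair $i,j$, if there is one. Suppose $m\in\mu\triangle\nu$ is not in that pair. Move it to the top if $m\in\mu$, and to the bottom if $m\in\nu$. Then (1) gives vanishing. If $\mu\triangle\nu=\{i,j\}$, make these two rays adjacent and use (1) or Lemma 6(c). ∎

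## 4. The highest weight structure

Let $\Delta_\lambda$ and $\nabla_\lambda$ come from the graphical bases in the upper and lower half-planes respectively. Totally order the $n$-subsets so that $\lambda<\mu$ whenever $\sum\lambda>\sum\mu$. The least subset is $o=\{n+1,\dots,N\}$. By (1) and §2.3,
$$\mathrm{Hom}^*(\Delta_\mu,\Delta_\lambda)=0=\mathrm{Hom}^*(\nabla_\lambda,\nabla_\mu)\quad(\lambda<\mu),\qquad \mathrm{Hom}^*(\Delta_\lambda,\nabla_\mu)=\delta_{\lambda\mu}\Lambda,$$
the last group being in degree $0$. So each $X\in\mathcal D_\Lambda$ is an iterated extension of the objects $\hom(X,\nabla_\lambda)^\vee\otimes\Delta_\lambda$.

In particular, there is a triangle $\Delta_\mu\to\nabla_\mu\to M_\mu$ in which
$$M_\mu\text{ is an iterated extension of the }\hom(\nabla_\mu,\nabla_\nu)^\vee\otimes\Delta_\nu,\qquad\nu<\mu.\tag{2}$$

For an initial segment $I$, let $\mathcal D_I\subset\mathcal D_R$ be generated by the $\Delta_\lambda$ with $\lambda\in I$. Call $P$ *projective in* $\mathcal D_I$ if it is an iterated extension of these unshifted objects and $\mathrm{Hom}^1(P,\Delta_\lambda)=0$ for all $\lambda\in I$.

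**Lemma 8.** If $P$ is projective in $\mathcal D_I$ and $\mu\in I$, then $\mathrm{Hom}^*(P,\Delta_\mu)$ and $\mathrm{Hom}^*(P,\nabla_\mu)$ are finite free and concentrated in degree $0$.

*Proof.* This is clear for $\nabla_\mu$. For $\Delta_\mu$, induct on $\mu$. By (2) and nonnegativity of degrees, $M_\mu$ is an iterated extension of objects $\Delta_\nu[s]$ with $\nu<\mu$ and $s\ge0$. Hence $\mathrm{Hom}^{\ge1}(P,M_\mu)=0$, and so $\mathrm{Hom}^{\ge2}(P,\Delta_\mu)=0$. Thus $\hom(P,\Delta_\mu)$ is a finite free complex in degrees at least $0$ that is exact in positive degrees. ∎

A *projective system* for $I$ consists of projectives $P_\kappa$, for $\kappa\in I$, where $P_\kappa$ is an iterated extension of $\Delta_\kappa$ by objects $\Delta_\lambda$ with $\lambda>\kappa$. Such systems exist by induction. To adjoin the next index $\mu$, choose generators of each $\mathrm{Hom}^1(P_\kappa,\Delta_\mu)$ and put
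$$P'_\kappa=\mathrm{Cone}\big(P_\kappa\to\Delta_\mu[1]^{\oplus r}\big)[-1],\qquad P'_\mu=\Delta_\mu.\tag{3}$$

By Lemma 8, $P=\bigoplus P_\kappa$ is a tilting generator. So $\mathcal D_I\simeq\mathrm{Perf}(T)$, where $T=\mathrm{End}(P)$ is finite free over $R$. The same holds over $\Lambda$, with $T_\Lambda=T\otimes_R\Lambda$. Write $e_\kappa$ for the idempotent of $P_\kappa$.

Over a field $k$, an object $X$ corresponds to a module exactly when
$$\mathrm{Hom}^{<0}(\Delta_\lambda,X)=0=\mathrm{Hom}^{<0}(X,\nabla_\lambda)\quad\text{for all }\lambda.$$
Indeed, the first condition kills $\mathrm{Hom}^{<0}(P,X)$ and the second kills $\mathrm{Hom}^{>0}(P,X)$. Conversely, $\Delta_\lambda$ and $\nabla_\lambda$ are modules. In particular, graphical tame objects of $\mathcal D_k$ are modules, and graphical tame objects of $\mathcal D_{\mathbb Z}$ are $\mathbb Z$-free modules.

The $P_\kappa$ exhibit the finite-dimensional $T_k$-modules as a highest weight category, with standard objects $\Delta_\lambda$ and costandard objects $\nabla_\lambda$. Its simple objects are the heads of the $\Delta_\lambda$, which are also the socles of the $\nabla_\lambda$. Initial segments correspond to Serre subcategories. We now identify the simple objects.

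Given $\nu$, read its elements as left brackets and the other main points as right brackets. Join matched brackets by arcs, called *cups*, and attach a ray to each unmatched element of $\nu$. Let $L_\nu^{\epsilon\epsilon'}$ be the resulting graphical system, with cups in the half-plane of sign $\epsilon$ and rays in the half-plane of sign $\epsilon'$. Put $L_\nu=L^{++}_\nu$. Only $L_o$ has no cups. The $L_\nu$ without rays are exactly the matchings that define $\mathcal A_n$.

**Lemma 9.**

(a) $L_\nu\in\mathcal D_{\mathbb Z}$, and $L_\nu\cong L_\nu^{+-}\cong L_\nu^{--}$ with no shift.

(b) Both $\mathrm{Hom}^*(L_\nu,\nabla_\lambda)$ and $\mathrm{Hom}^*(\Delta_\lambda,L_\nu)$ are $\mathbb Z$ in degree $d$ if $\lambda$ arises from $\nu$ by replacing the left endpoints of $d$ cups by their right endpoints. Otherwise they vanish.

(c) Over $k$, the $L_\nu$ are the simple modules. Each $\nabla_\mu$ has simple head $L_o$, and $[\nabla_\mu:L_o]=1$.

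*Proof.* Lemma 3(b) expresses an outermost cup as a cone of two rays. Repeating this shows that $L_\nu\in\mathcal D_{\mathbb Z}$.

Slides move the cups to either half-plane. They also move rays across cups, so we may ignore the cups and their endpoints when comparing upper and lower rays. Every remaining main point to the right of the first ray carries a ray. The upper and lower rays are thus two bases for these points, and they are related by moves covered by Lemma 5. This proves (a) up to shifts.

The formulas in (b) hold for $\mathrm{Hom}^*(L^{++}_\nu,\nabla_\lambda)$ and $\mathrm{Hom}^*(\Delta_\lambda,L_\nu^{--})$, since in each case the arcs meet only at main points. The first formula shows that $L_\nu$ is an extension of $\Delta_\nu$ and an object generated by lower $\Delta_\lambda$. So $\mathrm{Hom}^*(\Delta_\nu,L_\nu)$ is $\mathbb Z$ in degree $0$, and the shift for $L^{--}_\nu$ is zero. The complex $\hom(L_\nu^{+-},\nabla_\nu)$ has a single generator, of degree $0$, so the other shift is zero too. This proves (a) and (b).

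By (b), every simple submodule and every simple quotient of $L_\nu$ is the simple module indexed by $\nu$. That module occurs in $L_\nu$ exactly once. Hence $L_\nu$ is simple.

In $\hom(\nabla_\mu,L_\nu^{+-})$, each cup contributes degree $1$ or $2$. Therefore $\mathrm{Hom}^0(\nabla_\mu,L_\nu)=0$ for $\nu\neq o$.

Finally, consider the additive function $X\mapsto\sum_\lambda\chi\,\mathrm{Hom}^*(\Delta_\lambda,X)$. By (b) it is $1$ on $L_o$ and $0$ on the other simple modules. It is $1$ on $\nabla_\mu$, so $[\nabla_\mu:L_o]=1$. ∎

## 5. An integral second grading

Give each $t_j$ weight $1$. Call an $R$-algebra or module *graded* if it is presented as the base change of a weight-graded one that is finite over $S$. Since $R$ is flat over $S$, kernels, images and cokernels of homogeneous maps are graded.

**Proposition 10.** Every initial segment $I$ has a projective system such that $T$ is graded, the $e_\kappa$ have weight $0$, and each $\Delta_\lambda$ with $\lambda\in I$ occurs exactly once in $P_o$.

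*Proof.* For $I=\{o\}$ we have $T=R$. Assume the result for $I$, let $\mu$ be the next index, and put $M=M_\mu\in\mathcal D_I$. For $\nu\in I$, the modules
$$\Delta_\nu=e_\nu T\Big/\sum_{\kappa>\nu}e_\nu Te_\kappa T$$
are graded. We show that $M$ is a graded $T$-module, and then grade the enlarged system.

*Step 1: associated primes.* Let $P'$ be any extension of $P$ as in (3). Since $\mathrm{Hom}^*(\Delta_\mu,M)=0$, Lemma 8 shows that $\hom(P,M)$ is represented by the complex of free modules
$$\mathrm{Hom}(P',\Delta_\mu)\to\mathrm{Hom}(P',\nabla_\mu)$$
in degrees $-1$ and $0$. By (2) and Lemma 7, $M$ vanishes over the fraction field, so this map is injective. Thus $M$ is a $T$-module that is torsion and has projective dimension at most $1$ over $R$.

By the Auslander–Buchsbaum formula, its associated primes have height one. By (2) and Lemma 7, each has the form $\mathfrak p=(\alpha)$ with $\alpha=t_i-t_j$, and
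$$M_{\mathfrak p}\cong(\Delta_\nu/\alpha\Delta_\nu)_{\mathfrak p}\tag{4}$$
for a single $\nu=\nu(\mathfrak p)$. There is no shift in (4), because both sides are nonzero modules.

*Step 2: a cyclic generator.* For $k=\mathbb F_\ell$, the ordinary tensor product $M\otimes_Rk$ is the cokernel $\nabla_\mu/L_\mu$. By Lemma 9(c), it has simple head $L_o$ and contains $L_o$ once.

The projective cover of $L_o$ contains each $\Delta_\lambda$ with multiplicity $[\nabla_\lambda:L_o]=1$. It is a summand of $P_o\otimes k$, so it equals $P_o\otimes k$. Hence $\mathrm{Hom}(P_o,M)\otimes k$ is one-dimensional, and its nonzero elements are surjections.

As this holds for every $\ell$, we have $\mathrm{Hom}(P_o,M)\otimes_R\mathbb Z\cong\mathbb Z$. Lift a generator to $g:P_o\to M$. By Nakayama's lemma, $g$ is surjective and generates $\mathrm{Hom}(P_o,M)$.

*Step 3: the kernel of $g$.* Over the fraction field, $P_o=\bigoplus_{\lambda\in I}\Delta_\lambda$ with mutually orthogonal summands. So the free module $\mathrm{Hom}(P_o,\Delta_\nu)$ has rank one. For each associated prime $\mathfrak p$, choose a nonzero homogeneous map
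$$g_{\mathfrak p}:P_o\to\Delta_\nu/\alpha\Delta_\nu .$$
Under (4), the localisations of $g$ and $g_{\mathfrak p}$ are nonzero vectors in a one-dimensional space over $R_{\mathfrak p}/(\alpha)$. They therefore have the same kernel.

The module $\Delta_\nu/\alpha\Delta_\nu$ is free over $R/(\alpha)$, so it embeds in its localisation at $\mathfrak p$. Also $M$ embeds in the sum of its localisations at its associated primes. Hence
$$\ker g=\bigcap_{\mathfrak p}\ker g_{\mathfrak p}.$$
Every $\alpha$ is homogeneous, so this kernel is graded. Thus $M=P_o/\ker g$ is graded, and $g$ is homogeneous.

*Step 4: gluing.* We have $\mathrm{Hom}^*(P,\Delta_\mu[1])=\mathrm{Hom}^*(P,M)$ and $\mathrm{Hom}^*(\Delta_\mu,P)=0$. So $P\oplus\Delta_\mu[1]$ is a tilting generator of $\mathcal D_{I\cup\{\mu\}}$. Its endomorphism algebra is the graded algebra
$$\begin{pmatrix}T&0\\ M&R\end{pmatrix}.$$
Carry out (3) using homogeneous generators of $Me_\kappa$, and using the single generator $g$ when $\kappa=o$. The $P'_\kappa$ are then complexes of graded projective modules over this algebra, with homogeneous differentials. By flatness, $\mathrm{End}(\bigoplus P'_\kappa)$ is graded, with the required properties. ∎

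## 6. Proof of Theorem A

Apply Proposition 10 to the set of all indices. Setting $t=0$ makes $T_{\mathbb Z}$ a weight-graded ring.

The map $\Delta_\nu\to L_\nu$ is surjective over every $\mathbb F_\ell$, hence over $\mathbb Z$. The module $L_\nu$ is torsion-free and is simple over $\mathbb Q$. So the kernel is $\{x:xT_{\mathbb Z}e_\nu=0\}$, which is homogeneous, and $L_\nu$ is graded. Taking graded projective resolutions, we see that $\mathcal A_n$ is quasi-isomorphic to a dg ring $B=\bigoplus_wB_w$ with an additional weight grading.

By [AS2], after suitable shifts of the objects, $H^*(B)\cong H_n$ over $\mathbb Z$. We use the following properties of $H_n$ [K1].

- For matchings $a,b$, the group $e_aH_ne_b$ is a shifted tensor power of $\mathbb Z[x]/(x^2)$, where $\deg x=2$. There is one factor for each circle of $\bar a\cup b$. Write $1_{ab}$ for its lowest generator.
- The ring $e_aH_ne_a$ is $\mathbb Z[x_\gamma:\gamma\in a]/(x_\gamma^2)$, and $x_\gamma$ acts as $x$ on the circle through $\gamma$.
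- If $a$ and $b$ differ by one saddle, then multiplication by $1_{ab}$ from $e_bH_ne_d$ to $e_aH_ne_d$ is a merge or split map. In particular it is nonzero.

**Weight is proportional to degree.** Let $\mathsf w$ be the derivation of $H_n$ given by the weight. From $2x_\gamma\mathsf w(x_\gamma)=\mathsf w(x_\gamma^2)=0$ we get $\mathsf w(x_\gamma)=c_\gamma x_\gamma$.

If arcs $\gamma\in a$ and $\gamma'\in b$ share an endpoint, then $x_\gamma1_{ab}=1_{ab}x_{\gamma'}\ne0$, so $c_\gamma=c_{\gamma'}$. Each pair $j,j+1$ is joined in some matching, so all the $c_\gamma$ equal one integer $c$.

The derivation $\mathsf w-\frac c2\deg$ therefore acts on $e_aH_ne_b$ by a scalar $s_{ab}$, with $s_{aa}=0$. If $a$ and $b$ differ by a saddle, then $s_{ad}=s_{ab}+s_{bd}$ for all $d$. Any two matchings are connected by saddles. So for a fixed matching $a_0$, the difference $s_{ad}-s_{aa_0}$ is independent of $a$, and hence equals $-s_{da_0}$. Shifting the weights of the objects by half-integers makes all $s_{ab}$ zero. Then $H^i(B)$ has weight $ci/2$.

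**The constant $c$ is nonzero.** Suppose $c=0$, and let $L$ be a matching, regarded as a graded $T_{\mathbb Q}$-module. Map $R$ to $\mathbb Q[[h]]$ by $t_j\mapsto jh$.

The obstruction to extending a flat graded lift of $L$ from $\mathbb Q[h]/h^m$ to $\mathbb Q[h]/h^{m+1}$ is a class of weight $-m$ in $\mathrm{Ext}^2_{T_{\mathbb Q}}(L,L)$. This group has weight $c=0$, so all the obstructions vanish. We obtain a module $\hat L$ over $T\otimes_R\mathbb Q[[h]]$ that is free over $\mathbb Q[[h]]$ and lifts $L$.

By Lemma 9(b), some perfect complex $\mathrm{RHom}(\Delta_\lambda,\hat L)$ has Euler characteristic $-1$. Over $\mathbb Q((h))$, however, Lemma 7 makes the $\Delta_\lambda$ mutually orthogonal, and hence projective. The Euler characteristic is then nonnegative, a contradiction.

**Conclusion.** Since $c\ne0$, the weights $ci/2$ are distinct. Using canonical truncations, form the dg subring $B'=\bigoplus_i\tau_{\le i}B_{ci/2}$. Both the inclusion $B'\to B$ and the projection $B'\to H^*(B)$ are quasi-isomorphisms of dg rings. ∎

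## 7. Proof of Theorem B and Corollary C

Let $X$ be a matching of the main points. Let $\delta$ join endpoints of two different arcs of $X$ and be otherwise disjoint from $X$. Define $X_\delta$ by replacing those two arcs with $\delta$ and a push-off of their concatenation with $\delta$.

**Lemma 11.** Over $\mathbb Z$, the object $\tau_\delta X$ is, up to shift, the cone of a generator of the lowest nonzero group of $HF^*(X,X_\delta)$. That group is $\mathbb Z$.

*Proof.* By Lemma 2 we may assume $n=2$. Parallel transport carries the Lagrangian of a matching to that of the transported matching [SS]. So we may take $X=\{[1,2],[3,4]\}$ and $\delta=[2,3]$.

Then $X=L_{\{1,3\}}$ and $X_\delta=L_{\{1,2\}}$. The system $G=\tau_\delta X$ consists of an upper arc from $1$ to $3$ and a lower arc from $2$ to $4$. Resolving both arcs into rays shows that $G\in\mathcal D_{\mathbb Z}$. It is graphical, so it is a module over every $k$.

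Record the class of an object $E$ by the polynomial $\sum_\lambda\chi\,\mathrm{Hom}^*(E,\nabla_\lambda)\prod_{j\in\lambda}y_j$. Circles of intersection contribute zero, so
$$[G]=(y_1-y_3)(y_2-y_4)=(y_1-y_2)(y_3-y_4)+(y_1-y_4)(y_2-y_3)=[X]+[X_\delta].$$
Thus $G$ has exactly the two composition factors $X$ and $X_\delta$. Its lower arc misses $\Delta_{\{1,3\}}$, so $X$ is not a submodule. Over every $k$ we therefore have a nonsplit extension
$$0\to X_\delta\to G\to X\to0 .$$

By the description of $H_2$, the group $HF^*(X,X_\delta;\mathbb Z)$ is a shift of $H^*(S^2)$. It is nonzero in degree $1$ and zero in negative degrees, so its lowest degree is $1$. Lemma 1(a) identifies $G$ with the cone of a generator $X[-1]\to X_\delta$. ∎

We recall the following from [K1]. Push the arcs of a matching $X$ into a half-space to obtain a tangle. This tangle has a bounded complex $K(X)$ of graded projective $H_n$-modules, well defined up to homotopy equivalence and shifts.

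- For an upper matching $a$, the complex $K(a)$ is the projective module of $e_a$.
- The bigraded group of homotopy classes of maps $K(X)\to K(X')$ is the Khovanov homology of the link with bridge diagram $(X,X')$, up to shifts.
- Let $\delta_i=[i,i+1]$. For one of the two orientations of $\mathbb R^3$, the twist $\tau_{\delta_i}$ acts by an autoequivalence $\sigma_i$ with the following property. The complex $\sigma_iK(a)$ is a shift of $K(a)$ if $a$ joins $i$ to $i+1$. Otherwise it is a shift of the cone of the lowest generator $K(a)\to K(a_{\delta_i})$.

Totalisation is an exact functor from these complexes to dg modules over $H_n$. On morphism groups it collapses the bigrading to the single grading $i-j$.

**The isomorphism.** By Theorem A, we can choose an exact equivalence $\Phi$ from the triangulated category generated by the upper matchings to the category generated by the dg modules $\mathrm{Tot}\,K(a)$, with $\Phi(a)=\mathrm{Tot}\,K(a)$. We claim that every matching $X$ lies in its domain and that, up to shift,
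$$\Phi(X)\cong\mathrm{Tot}\,K(X).\tag{5}$$

The full twist acts trivially on matchings. So every $X$ has the form $\beta a$, with $a$ an upper matching and $\beta$ a positive word in the $\tau_{\delta_i}$. We induct on the length of $\beta$, for all $a$ at once.

Consider $\beta\tau_{\delta_i}a$. If $a$ joins $i$ to $i+1$, this is $\beta a$. Otherwise Lemma 11 expresses it as the cone of a lowest generator $\beta a\to\beta a_{\delta_i}$. Since the $\sigma_j$ are equivalences, $\mathrm{Tot}\,K(\beta\tau_{\delta_i}a)$ is likewise the cone of a lowest generator
$$\mathrm{Tot}\,K(\beta a)\to\mathrm{Tot}\,K(\beta a_{\delta_i}).$$
By induction the sources and targets correspond under $\Phi$. The generators are unique up to sign, so the cones correspond as well. This proves (5).

The isomorphism (5) is unique up to sign, because $HF^0(X,X)=\mathbb Z$. Taking morphisms identifies $HF^*(X,X';\mathbb Z)$ with collapsed Khovanov homology, compatibly with products.

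It remains to check the overall shift and the choice of orientation of $\mathbb R^3$, which is the same for all links. Both are fixed by the rational isomorphism $Kh^d_{\rm symp}\cong\bigoplus_{i-j=d}Kh^{i,j}$ of [AS2]. The collapsed rational homologies of the two trefoils lie in degrees $\pm(1,3,3,6)$. These are not shifts of one another, which fixes the orientation. Rational Khovanov homology is always nonzero and finite-dimensional, which fixes the shift.

**Saddle maps.** Let $\delta$ be as in Theorem B, and let $\tilde X$ be the half-twisted matching at the output of the saddle. Waldron's map
$$f_\delta:HF^*(X,X')\to HF^*(\tilde X,X')$$
counts sections over a strip with one singular fibre. Push that fibre into a bubble on the boundary component labelled $X$. The deformation and gluing lemmas of [W, §2.3] show that $f_\delta$ is the product with a class $\xi\in HF^*(\tilde X,X)$ that does not depend on $X'$.

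Now take $X'=X$, so that $\xi=f_\delta(1)$. The saddle merges two components of an unlink. After shrinking one component along $\delta$, it is the saddle of a stabilisation. By [W, §5.4], it sends $r\otimes1$ to $\pm r$. So $\xi$ is a lowest generator.

Khovanov's saddle map is induced by a map of tangle complexes [K2]. It too is therefore composition with a class independent of $X'$. For $X'=X$ it is the merge map of an unlink, so that class is also a lowest generator. It must equal $\pm\Phi(\xi)$. This proves Theorem B. ∎

**Proof of Corollary C.** In Blanchet's model [B], integral Khovanov homology is functorial with no sign ambiguity. By [MWW], this functoriality extends to cobordisms in $S^3\times[0,1]$. Choose an isomorphism from Theorem B for each link, and transport the bigrading and the cobordism maps along it. ∎

## References

[AHM] A. Alishahi, K. Hendricks, C. Y. Mak, *Symmetries of symplectic Khovanov–Rozansky homology*, arXiv:2611.23437.

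[AJS] H. H. Andersen, J. C. Jantzen, W. Soergel, *Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$*, Astérisque 220 (1994).

[AS1] M. Abouzaid, I. Smith, *The symplectic arc algebra is formal*, Duke Math. J. 165 (2016).

[AS2] M. Abouzaid, I. Smith, *Khovanov homology from Floer cohomology*, J. Amer. Math. Soc. 32 (2019).

[B] C. Blanchet, *An oriented model for Khovanov homology*, J. Knot Theory Ramifications 19 (2010).

[BM] T. Braden, R. MacPherson, *From moment graphs to intersection cohomology*, Math. Ann. 321 (2001).

[C] Z. Cheng, *Bigrading the symplectic Khovanov cohomology*, Algebr. Geom. Topol. 23 (2023).

[F] P. Fiebig, *Sheaves on moment graphs and a generalization of Verma flags*, Adv. Math. 217 (2008).

[GPS] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).

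[K1] M. Khovanov, *A functor-valued invariant of tangles*, Algebr. Geom. Topol. 2 (2002).

[K2] M. Khovanov, *An invariant of tangle cobordisms*, Trans. Amer. Math. Soc. 358 (2006).

[KS] M. Khovanov, P. Seidel, *Quivers, Floer cohomology, and braid group actions*, J. Amer. Math. Soc. 15 (2002).

[LS] E. LePage, V. Shende, *Aganagic's invariant is Khovanov homology*, arXiv:2505.00327.

[M] C. Manolescu, *Nilpotent slices, Hilbert schemes, and the Jones polynomial*, Duke Math. J. 132 (2006).

[MS] C. Y. Mak, I. Smith, *Fukaya–Seidel categories of Hilbert schemes and parabolic category $\mathcal O$*, J. Eur. Math. Soc. 24 (2022).

[MWW] S. Morrison, K. Walker, P. Wedrich, *Invariants of 4-manifolds from Khovanov–Rozansky link homology*, Geom. Topol. 26 (2022).

[P] M. Poźniak, *Floer homology, Novikov rings and clean intersections*, Amer. Math. Soc. Transl. Ser. 2, 196 (1999).

[S] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, European Mathematical Society, 2008.

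[SS] P. Seidel, I. Smith, *A link invariant from the symplectic geometry of nilpotent slices*, Duke Math. J. 134 (2006).

[W] J. W. Waldron, *An invariant of link cobordisms from symplectic Khovanov homology*, arXiv:0912.5067.
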